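# Character identities and a stable trace formula for the space of nondegenerate Hermitian matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We develop the spectral side of endoscopy for the space $X$ of nondegenerate Hermitian matrices, in every rank. Locally, we show that the densities in Beuzart-Plessis's Plancherel formula for $X$ are stable and are twisted characters of $\mathrm{GL}_n(F)$, and we prove endoscopic character identities for the other pairings of Feigon–Lapid–Offen functionals. Globally, for definite forms, we stabilize both sides of the relative trace formula of $X\times X$. Its stable part is an integral over the $L^2$-automorphic spectrum of $\mathrm{GL}_n$, continuous and residual spectra included. The proofs rest on a purely local comparison between the Jacquet–Ye and Jacquet–Rallis transfers.

## 1 Introduction

Fix a quadratic extension $E/F$ of local fields of characteristic zero, with character $\eta$. The group $G=\mathrm{GL}_n(E)$ acts on the space $X$ of invertible Hermitian matrices by $x\cdot g=g^*xg$. Put $G'=\mathrm{GL}_n(F)$. For a tempered representation $\sigma$ of $G'$, the functionals of Feigon, Lapid and Offen [FLO] give an equivariant map $\varphi\mapsto W^\sigma_\varphi$ from $C_c^\infty(X)$ to the Whittaker model of the base change $\mathrm{BC}(\sigma)$. When $\mathrm{BC}(\sigma)=\mathrm{BC}(\sigma')$ we obtain a $G$-invariant distribution on $X\times X$,
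$$Z_{\sigma,\sigma'}(\varphi_1\otimes\bar\varphi_2)=\langle W^\sigma_{\varphi_1},W^{\sigma'}_{\varphi_2}\rangle .$$
Beuzart-Plessis [BP] proved that the $Z_{\sigma,\sigma}$ are the densities in the Plancherel formula for $X$.

The geometric invariant of a pair $(x,y)\in X\times X$ is the characteristic polynomial $a$ of $x^{-1}y$. We call the pair *regular* if $a$ is separable. Several regular orbits can share the same $a$, and this raises two questions.

1. Local version: are the $Z_{\sigma,\sigma}$ stable, and do the other $Z_{\sigma,\sigma'}$ come from smaller spaces?
2. Global version: is the stable part of the relative trace formula of $X\times X$ an integral, over the automorphic spectrum of $G'$, of Euler products of Plancherel densities?

The second question is the speculation that closes [BP], where it is drawn from Sakellaridis–Venkatesh [SV, §17]. It is pointed out there that even the meaning of the residual terms is unclear.

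### 1.1 Character identities

Realize $\sigma$ in its unitary Kirillov model and let $M$ be multiplication by $\eta\circ\det$ on that model. Let $e=(0,\dots,0,1)$. For a matrix $A$ and a row vector $\xi$, let $\delta(A,\xi)$ be the determinant with rows $\xi A^{n-1},\dots,\xi A,\xi$. With $\lambda=\varepsilon(\frac12,\eta,\psi)$, set
$$\epsilon_n(x)=\lambda^{-n(n-1)/2}\,\eta(\det x)^{n-1}.$$
Up to a constant, this is the Kottwitz sign of the unitary group of $x$. On regular pairs $Z_{\sigma,\sigma'}$ is a smooth function (Lemma 2.3.1).

**Theorem 1.** *Let $\sigma$ be tempered. On the set of $A\in G'$ with separable characteristic polynomial $a$ and $\delta(A,e)\neq0$, the distribution $f\mapsto\operatorname{Trace}(\sigma(f)M)$ equals $\eta(\delta(A,e))\,\theta_\sigma(a)$ for a smooth function $\theta_\sigma$. For every regular pair,*
$$Z_{\sigma,\sigma}(x,y)=\epsilon_n(x)\,\theta_\sigma(a).$$

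So the Plancherel densities, which were defined only implicitly through a transfer of test functions, are stable and are given by a Shintani-type formula.

By [AC], two tempered representations with the same base change can be written $\sigma_1\times\sigma_2$ and $\sigma_1\eta\times\sigma_2$, with $\sigma_i$ tempered on $\mathrm{GL}_{n_i}(F)$. Let $a=a_1a_2$ with $a_i$ monic of degree $n_i$, and let $\operatorname{Res}(a_1,a_2)=\prod(\alpha_1-\alpha_2)$, where $\alpha_i$ runs over the roots of $a_i$. The discriminant of a Hermitian form of rank $m$ is $(-1)^{m(m-1)/2}\det$. Put
$$d(a_1,a_2)=\frac{|\operatorname{Res}(a_1,a_2)|}{|a_1(0)|^{n_2/2}|a_2(0)|^{n_1/2}},\qquad \epsilon(a_1,a_2;x,y)=\epsilon_n(x)\,\eta\big(\operatorname{Res}(a_1,a_2)\operatorname{disc}(y|_{\ker a_1(x^{-1}y)})\big).$$

**Theorem 2.** *For tempered $\sigma_1,\sigma_2$ and every regular pair,*
$$Z_{\sigma_1\times\sigma_2,\ \sigma_1\eta\times\sigma_2}(x,y)=\sum_{a=a_1a_2}\frac{\epsilon(a_1,a_2;x,y)}{d(a_1,a_2)}\,\theta_{\sigma_1}(a_1)\,\theta_{\sigma_2}(a_2),$$
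*the sum being over factorizations over $F$ with $\deg a_i=n_i$.*

For $p$-adic $F$ the distributions are locally integrable, so both theorems hold on all test functions. If $\Phi^{n_1,n_2}$ is an endoscopic transfer of $\Phi$ (§4.4), Theorem 2 then reads
$$Z_{\sigma_1\times\sigma_2,\ \sigma_1\eta\times\sigma_2}(\Phi)=(Z_{\sigma_1,\sigma_1}\otimes Z_{\sigma_2,\sigma_2})(\Phi^{n_1,n_2}).$$
For $F=\mathbb R$ we make no claim along the singular set.

### 1.2 The stable trace formula

Now let $E/F$ be a quadratic extension of number fields, and let $S_0$ be the set of real places that become complex in $E$. Let $X^+$ be the set of $x\in X(\mathbb A)$ that are positive definite at $S_0$ and satisfy $\eta(\det x)=1$. The last condition says that the orbit of $x$ has a rational point. For $\Phi\in C_c^\infty(X^+\times X^+)$ set
$$\mathrm{RTF}(\Phi)=\int_{G(F)\backslash G(\mathbb A)}\ \sum_{x,y\in X(F)}\Phi(x\cdot g,y\cdot g)\,dg,\qquad \mathrm{STF}_n(\Phi)=\sum_a SO(a,\Phi).$$
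Here $a$ runs over monic polynomials of degree $n$ over $F$ with $a(0)\ne0$, separable or not, and $SO$ is the adelic stable orbital integral (§5.1). Let $\Pi(G')$ be the $L^2$-automorphic spectrum of $G'$, with its Plancherel measure $d\sigma$.

**Theorem 3.** *Assume that $S_0$ is nonempty and has even cardinality; for instance, $E$ is a CM field and $[F:\mathbb Q]$ is even. Then for every $\Phi\in C_c^\infty(X^+\times X^+)$,*
$$\mathrm{RTF}(\Phi)=\sum_{n_1+n_2=n}(\mathrm{STF}_{n_1}\otimes\mathrm{STF}_{n_2})(\Phi^{n_1,n_2}),\qquad \mathrm{STF}_n(\Phi)=\int_{\Pi(G')}\mathcal Z_\sigma(\Phi)\,d\sigma .$$
*The two terms with $n_1n_2=0$ equal $\mathrm{STF}_n(\Phi)$. The integral converges absolutely after summation over the finite fibers of $\mathrm{BC}$.*

The distribution $\mathcal Z_\sigma$ is defined in §5.2. It is zero if a cuspidal constituent of $\sigma$ is $\eta$-invariant. Otherwise, if $\sigma$ is induced from cuspidal representations, it is the expected Euler product: for $\Phi$ factorizable and $S$ large,
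$$\mathcal Z_\sigma(\Phi)=\operatorname{vol}(K^S)\,\frac{L^S(1,\sigma\times\sigma^\vee\eta)}{L^{S,*}(1,\sigma\times\sigma^\vee)}\prod_{v\in S}Z_{\sigma_v,\sigma_v}(\Phi_v).\tag{1.2.1}$$
The star denotes the leading Laurent coefficient. For a Speh representation $\mathrm{Sp}(\tau,m)$ the speculation needs a correction. The term is built from residues of Euler products, and its Hecke eigenvalues are those of
$$\tau|\cdot|^{\frac{m-1}2}\boxplus\tau\eta|\cdot|^{\frac{m-3}2}\boxplus\dots\boxplus\tau\eta^{m-1}|\cdot|^{\frac{1-m}2}$$
rather than those of $\mathrm{Sp}(\tau,m)$.

### 1.3 Tools: a comparison of two transfers

The main new tool is Theorem 3.3.1. It constructs an operator that turns mirabolic orbital integrals on $X\times X$ into products of Kloosterman integrals, and that is the same for $X$ and for its split form $G'$. Consequently the Jacquet–Rallis and Jacquet–Ye transfers determine each other, with exact constants.

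The geometric side of endoscopy for $X$ has been studied before. Xiao [Xi] obtained endoscopic transfer for unitary Lie algebras from the Jacquet–Rallis transfer and parabolic descent, and our proof of Theorem 2 is a spectral version of his idea. Leslie described the endoscopic varieties [Le2]. In [Le1] he proved a fundamental lemma for the Hecke module generated by the basic function, using a global comparison that also gives a weak transfer of local relative characters. The first identity of Theorem 3 follows Kottwitz's method [K1]; the new content is the second.

Our Hankel transform comes from the rank one identities of Jacquet [J1] and W. Zhang [Zh], and the $L^2$ view of Jacquet–Rallis integrals comes from [BP2]. The decomposition of periods of cuspidal Eisenstein series into Euler products is due to Lapid–Rogawski [LR], Offen [O1] and [FLO]. Periods of residual forms for Galois pairs were studied by Yamana [Ya]. For $n=2$, Theorem 1 is close to Sakellaridis's transfer operators [Sa].

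### 1.4 General notation

- Until Section 5, $F$ is local and $\psi$ is a nontrivial additive character of $F$. Characters are applied to matrices through the determinant.
- $R$ denotes right translation, and $w=w_n$ is the antidiagonal permutation matrix.
- Étale $F$-algebras carry the character $\psi\circ\mathrm{Tr}$, its self-dual measure and the normalized absolute value.
- For a monic polynomial $a$ we put $F_a=F[Y]/(a)$.

## 2 Kloosterman integrals and FLO functionals

### 2.1 Groups and normalization of measures

We treat together the two algebras $D=E$ and $D=F\times F$, with norm $\mathrm{Nm}$. In the first case put $\eta_D=\eta$ and $\omega=1$. In the second (*split*) case put $\eta_D=1$ and $\omega(z_1,z_2)=\eta(z_1)$. Columns and rows over $D$ form the spaces $D^n$ and $D_n$.

In Sections 2 and 3, $G=G_n=\mathrm{GL}_n(D)$ and $X=X_n$ is the set of Hermitian elements of $G$. In the split case the first projection identifies $X$ with $G'$, and $x\cdot(g_1,g_2)={}^tg_2xg_1$. Put $|g|=|\mathrm{Nm}\det g|$ for $g\in G$. Let $P$ be the stabilizer of $e$, let $N$ be the upper unipotent subgroup with $\psi_n(u)=\psi(\mathrm{Tr}\sum u_{i,i+1})$, and let $P',N'$ be their analogues in $G'$. Let $T\subset X$ be the set of diagonal matrices.

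The invariant measures $dg$ and $dx$ are the additive measures on the entries divided by $|g|^n$ and $|\det x|^n$. On $P$ we use the right Haar measure $dg\,db$, where $p=\left(\begin{smallmatrix}g&b\\&1\end{smallmatrix}\right)$. Almost every $x$ is uniquely of the form
$$[x',u,t]=\begin{pmatrix}x'&\\&t\end{pmatrix}\cdot\begin{pmatrix}1&u\\&1\end{pmatrix},\qquad x'\in X_{n-1},\ u\in D^{n-1},\ t\in F^\times,$$
and
$$[x',u,t]\cdot p=[x'\cdot g,\,g^{-1}(u+b),\,t],\qquad dx=|\det x'|\,|t|^{-n}\,dx'\,du\,dt.\tag{2.1.1}$$
Choosing $g_\xi$ with $eg_\xi=\xi$, we have
$$\int_{N\backslash G}f(g)|g|\,dg=\int_{D_n}\int_{N\backslash P}f(pg_\xi)\,dp\,d\xi.\tag{2.1.2}$$

### 2.2 Reminder on Jacquet–Ye's transfer

For $\varphi\in C_c^\infty(X)$, $g\in G$ and $t\in T$ put
$$\Omega_\varphi(g)(t)=\prod_k\eta_D(t_k)^{n-k}\int_N\varphi(t\cdot ug)\psi_n(u)^{-1}du.$$
A function $\varphi$ for $D=E$ *matches* a function $f$ for split $D$ if $\Omega_\varphi(1)=\Omega_f(1)$.

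Every tempered $\sigma$ is realized, by restricting Whittaker functions, on $L^2(N'\backslash P',\psi_n)$, which is irreducible under $P'$. The formula $(\iota_\sigma W)(g)=\overline{W(w\,{}^tg^{-1})}$ defines an antiunitary involution with $\iota_\sigma\sigma(g)=\sigma({}^tg^{-1})\iota_\sigma$. For split $D$ we put $f^\vee(g)=f(g^{-1})$ and define a Whittaker function on $G'\times G'$ by
$$W^\sigma_f=\sum_W\sigma(f^\vee)W\otimes\iota_\sigma W,\tag{2.2.1}$$
the sum being over an orthonormal basis. Thus $W_f^\sigma(1)$ is the Bessel distribution of $\sigma$.

We use the following known results. (Our conventions differ from those of [BP] and [FLO] by a contragredient and a twist of $\sigma$, and by the sign of $\psi$.)

**(A)** Every $\varphi$ matches some $f$, and conversely [J1], [AG].

**(B)** For $D=E$ there is a unique equivariant map $\varphi\mapsto W^\sigma_\varphi$ into the Whittaker model of $\mathrm{BC}(\sigma)$ such that $W^\sigma_\varphi(1)=W^\sigma_f(1)$ for matching functions [FLO, Theorem 12.4]. This also holds for unitary generic $\sigma$.

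**(C)** For both $D$, the map $\sigma\mapsto W^\sigma_\varphi\in L^2(N\backslash P,\psi_n)$ is weakly continuous on $\mathrm{Temp}(G')$, and locally bounded by a continuous seminorm of $\varphi$. Indeed the values $W^\sigma_\varphi(g)$ are continuous in $\sigma$, so only the bound matters. In the split case the norm is $\|\sigma(f^\vee)\|_{HS}$. For $D=E$, the Jacquet integral is an isometry that identifies the FLO functionals with normalized open periods, and these are holomorphic along the unitary axis [FLO, Theorem 12.4 and Appendix A].

**(D)** There is an isometry $\mathcal B:L^2(T,\delta_{B'}(t)d^\times t)\to L^2(\mathrm{Temp}(G'),d\mu_{G'})$ that sends $\Omega_\varphi(g)$ to $\sigma\mapsto W^\sigma_\varphi(g)$, for both $D$. Here $\delta_{B'}$ is the modular character of the Borel subgroup and $\mu_{G'}$ is the Plancherel measure. Moreover
$$\int_{N\backslash P}\|\Omega_\varphi(p)\|^2dp=\|\varphi\|^2_{L^2(X)}.\tag{2.2.2}$$
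These are the local Kuznetsov formula [BP, §2.3] and the Plancherel formulas for $X$ [BP, §6] and for $G'$.

For $\Phi=\varphi_1\otimes\bar\varphi_2$ and arbitrary tempered $\sigma,\sigma'$ define
$$\mathcal T(\Phi)=\int_{N\backslash P}\Omega_{\varphi_1}(p)\otimes\overline{\Omega_{\varphi_2}(p)}\,\omega(p)\,dp,\qquad Z_{\sigma,\sigma'}(\Phi)=\int_{N\backslash P}W^\sigma_{\varphi_1}(p)\overline{W^{\sigma'}_{\varphi_2}(p)}\,\omega(p)\,dp.$$
By (2.2.2), $\|\mathcal T(\Phi)\|\le\|\varphi_1\|\|\varphi_2\|$. Both maps extend continuously to $C_c^\infty(X\times X)$. If $\Lambda$ is one of them and $\phi$ is a Schwartz function on $D_n$, set
$$\Lambda(\Phi\otimes\phi)=\int_{D_n}\phi(\xi)\,\omega(g_\xi)\,\Lambda(R(g_\xi)\Phi)\,d\xi.\tag{2.2.3}$$
By (2.1.2), this replaces $\int_{N\backslash P}dp$ by $\int_{N\backslash G}\phi(eg)|g|dg$. We also allow $\phi$ to be the Dirac mass at $e$, and then identify $\Phi\otimes\phi$ with $\Phi$. Fubini's theorem gives
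$$(\mathcal B\otimes\bar{\mathcal B})\,\mathcal T(\Phi\otimes\phi)(\sigma,\sigma')=Z_{\sigma,\sigma'}(\Phi\otimes\phi)\quad\text{almost everywhere.}\tag{2.2.4}$$

### 2.3 Regularity of relative characters

**Lemma 2.3.1.** *Let $D=E$ and $\mathrm{BC}(\sigma)=\mathrm{BC}(\sigma')$. Then $Z_{\sigma,\sigma'}$ is smooth on regular pairs. If $F$ is $p$-adic, it is locally integrable on $X\times X$.*

*Proof.* For $x,y$ in the same orbit, the $p$-adic statement is due to Hakim [Ha]. Here is an argument that covers all pairs.

By invariance it suffices to work near a pair with $x^{-1}y$ semisimple. Let $\mathfrak m$ be the space of matrices that are self-adjoint for both $x$ and $y$. It is isomorphic to the Lie algebra of the stabilizer $G_{x,y}$, and $B\mapsto(x,y(1+B))$ is a slice. A generalized matrix coefficient of an irreducible representation has nilpotent wave front set ([AGS, Theorem A]; over $\mathbb R$ this is classical). So the restriction $\Theta$ of $Z_{\sigma,\sigma'}$ to the slice has nilpotent wave front set at $0$. At a regular pair $\mathfrak m$ has no nonzero nilpotent element, which gives smoothness.

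Let $F$ be $p$-adic, and cut $\Theta$ off by an invariant open and closed neighborhood of $0$. Harish-Chandra's extension of Howe's theorem [HC, §11] provides a lattice $\mathfrak l$ and a conic neighborhood $V$ of the nilpotent cone with the following property. An invariant distribution that kills $\mathbf 1_{B+\mathfrak l}$ for all large $B\notin V$ agrees, on $\mathfrak l$-invariant functions, with an invariant distribution of compactly generated support. By scaling, the same $V$ works for all dilates of $\mathfrak l$.

By the wave front condition, $\hat\Theta$ satisfies this hypothesis for a large dilate. Hence, near $0$, $\Theta$ is the Fourier transform of an invariant distribution of compactly generated support. Such a transform is locally integrable [HC, Theorem 4.4]. ∎

## 3 Comparison of the Jacquet–Rallis and Jacquet–Ye transfers

### 3.1 Mirabolic orbital integrals

Let $\mathcal A_n$ be the manifold of pairs $(a,c)$ with $a$ monic separable of degree $n$, $a(0)\ne0$ and $c\in F_a^\times$. Put $\mathfrak d(a,c)=\det(\mathrm{Tr}\,cY^{i+j})_{0\le i,j<n}$.

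Let $(x,y)$ be regular and $A=x^{-1}y$. The group $G$ acts on rows by $\xi\mapsto\xi g$ and on columns by $u\mapsto g^{-1}u$. The invariants $(a,c)$ of $(x,y,\xi)$ and $(a,b)$ of $(x,y,u)$ are defined by
$$\mathrm{Tr}(cY^i)=\xi A^ix^{-1}\xi^*,\qquad \mathrm{Tr}(bY^i)=u^*xA^iu .$$
Through $A$, identify $D^n$ with $D_a=D\otimes F_a$, writing $u\leftrightarrow z$. Identify $D_n$ with $D_a$ by the trace pairing, writing $\xi\leftrightarrow\zeta$. Then $x$ is the form $\mathrm{Tr}_{D_a/D}(\kappa\bar zz')$ for some $\kappa\in F_a^\times$, and
$$b=\kappa\,\mathrm{Nm}(z),\qquad c=\kappa^{-1}\mathrm{Nm}(\zeta).\tag{3.1.1}$$
If $z$ or $\zeta$ is invertible we may normalize it to $1$. So, for rows as for columns, each point of $\mathcal A_n$ corresponds to exactly one orbit, and that orbit is free. These orbits fill an open set of full measure. With $\delta(A,u)=\det(A^{n-1}u,\dots,u)$, we have
$$\mathfrak d(a,b)=\mathrm{Nm}\,\delta(A,u)\cdot\det x,\qquad \mathfrak d(a,c)=\mathrm{Nm}\,\delta(A,\xi)/\det x.\tag{3.1.2}$$

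Define transfer factors as follows.

- For split $D$: $\Delta_n(x,y,\xi)=\omega(\delta(A,\xi))$ and $\Delta_n(x,y,u)=\omega(\delta(A,u))$.
- For $D=E$: $\Delta_n(x,y,\xi)=\epsilon_n(x)$ and $\Delta_n(x,y,u)=\lambda^{-n}\epsilon_n(x)$.

Put $\varrho=|\det x\det y|^{1/2}$. Let $\mu(\Phi\otimes\phi)$ be the image in $\mathcal A_n$ of the measure $\Delta_n\Phi\,\phi\,dx\,dy\,d\xi$. It satisfies (2.2.3). For a function $\phi$ on columns, let $\mu'(\Phi\otimes\phi)$ be the image of $\Delta_n\Phi\,\phi\,\varrho\,dx\,dy\,du$.

Let $m_n$ and $m'_n$ be the quotients by $dg$ of the invariant measures $\varrho^{-1}dx\,dy\,d\xi$ and $\varrho\,dx\,dy\,du$. They are powers of $|a(0)|$ times measures defined by gauge forms, and the actions for the two algebras become isomorphic over $E$. So, up to constants that play no role, they do not depend on $D$.

In the split case, the action of $D_a^\times$ on $z$ shows that $m'_n$ induces an additive Haar measure on each fiber $F_a$. The equivariant map $u\mapsto u^*x$ shows that $m_n=|a(0)|^{-1}m'_n$. Let $\mathcal M_n$ and $\mathcal M'_n$ be the Hilbert spaces of measures whose densities lie in $L^2(m_n)$ and $L^2(m_n')$ respectively.

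**Lemma 3.1.1.** *Let $\Phi$ be bounded, measurable and compactly supported, and let $\phi$ be a Schwartz function or the Dirac mass at $e$. Then the image of $|\Phi\otimes\phi|\,dx\,dy\,d\xi$ lies in $\mathcal M_n$, and the integral (2.2.3) for $\mu$ converges in $\mathcal M_n$.*

*Proof.* We may take $\Phi=\varphi\otimes\varphi$ with $0\le\varphi\in C_c^\infty(X)$. For Schwartz $\phi$, the squared norm is bounded by a constant times
$$\int_G\langle R(g)\varphi,\varphi\rangle^2\int_{D_n}|\phi(\xi g)\phi(\xi)|\,d\xi\,dg .$$
The coefficient $\langle R(g)\varphi,\varphi\rangle$ is bounded by Harish-Chandra's function $\Xi(g)$ times a power of a log-norm $\ell(g)$ [BP, §§2.2, 3.2]. On its support, $|g|$ stays in a compact subset of $\mathbb R_{>0}$. In Cartan coordinates $\alpha_i$ the inner integral is $\ll\prod\min(1,|\alpha_i|^{-1})$, which decays exponentially in $\ell(g)$ on that support. Since $\Xi^2\ell^{-r}$ is integrable for large $r$, the integral converges.

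The Dirac case follows, because its image measure is dominated by the one obtained from a larger $\Phi$ and a function $\phi\geq0$ supported near $e$.

Finally take $g_\xi=zk$ with $z\in D^\times$ and $k$ in a maximal compact subgroup. Translation by $z$ dilates $c$ by $\mathrm{Nm}\,z$. So $\|\mu(R(g_\xi)\Phi)\|\ll|\mathrm{Nm}\,z|^{-n/2}$, while $d\xi$ is a multiple of $|\mathrm{Nm}\,z|^nd^\times z\,dk$. ∎

### 3.2 A Hankel transform

For $\phi\in C_c^\infty(D^n)$ put $\hat\phi(\xi)=\int\phi(u)\psi(\mathrm{Tr}\,\xi u)du$. The proof of Lemma 3.1.1 shows that $\mu'(\Phi\otimes\phi)\in\mathcal M'_n$.

**Lemma 3.2.1.** *There is an isomorphism $\mathsf H:\mathcal M'_n\to\mathcal M_n$, independent of $D$, with $\mathsf H\mu'(\Phi\otimes\phi)=\mu(\Phi\otimes\hat\phi)$.*

*Proof.* Let $\eta_a$ be the composite of $\eta$ with the norm of $F_a$. On the fiber over $a$, define $\nu=\mathsf H\nu'$ by requiring, for unitary characters $\chi$ of $F_a^\times$,
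$$\int\chi(c)^{-1}|c|^{-\frac12}\nu(dc)=\frac{\eta(\mathfrak d(a,1))}{|a(0)|^{1/2}}\,\gamma(\tfrac12,\chi)\gamma(\tfrac12,\chi\eta_a)\int\chi(b)|b|^{-\frac12}\nu'(db).\tag{3.2.1}$$
The $\gamma$-factors have modulus one. By the Plancherel theorem for $F_a^\times$ and the relation $m_n=|a(0)|^{-1}m_n'$, the map $\mathsf H$ is unitary.

It suffices to check (3.2.1) for a fixed regular pair $(x,y)$, with $\nu'$ and $\nu$ the images of $\Delta_n\phi\varrho\,du$ and $\Delta_n\hat\phi\,d\xi$. All the integrals converge absolutely, so we may then integrate over $(x,y)$.

Comparing self-dual measures gives $|\det x|\,du=|\kappa|\,dz$. Let $u_0,\xi_0$ correspond to $z=1$, $\zeta=1$, and let $\omega_a$ be the composite of $\omega$ with the norm $D_a\to D$. By (3.1.1), the two integrals in (3.2.1) are Tate integrals over $D_a$. By Tate's functional equation their ratio is
$$\frac{|\det x|}{\varrho}\cdot\frac{\Delta_n(x,y,\xi_0)}{\Delta_n(x,y,u_0)}\cdot\gamma(\tfrac12,\omega_a\cdot\chi\circ\mathrm{Nm}).$$
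The first factor is $|a(0)|^{-1/2}$.

If $D$ is split, the $\gamma$-factor is $\gamma(\frac12,\chi\eta_a)\gamma(\frac12,\chi)$, and $\delta(A,\xi_0)\delta(A,u_0)=\mathfrak d(a,1)$. This gives (3.2.1).

If $D=E$, the second factor is $\lambda^n$ and the $\gamma$-factor is $\lambda_a^{-1}\gamma(\frac12,\chi)\gamma(\frac12,\chi\eta_a)$. Here Langlands' constant $\lambda_a$ is the Weil index of $\mathrm{Tr}_{F_a/F}\mathrm{Nm}(z)$. Diagonalizing the trace form of $F_a$ gives $\lambda_a=\lambda^n\eta(\mathfrak d(a,1))$, and (3.2.1) follows again. ∎

### 3.3 Unfolding

**Theorem 3.3.1.** *There is an isomorphism $\mathcal U_n$, independent of $D$, from $\mathcal M_n$ onto an $L^2$ space on $T\times T$ with a positive continuous weight, such that*
$$\mathcal U_n\,\mu(\Phi\otimes\phi)=\mathcal T(\Phi\otimes\phi).$$

*Proof.* Both Hilbert spaces of functions on $T\times T$ embed continuously in $L^2_{\rm loc}$. By (2.2.3) and Lemma 3.1.1, it is therefore enough to treat the Dirac mass. We use induction on $n$. For $n=1$, $\mu(\Phi)$ is $\Phi\,d^\times x\,d^\times y$ in the coordinates $(y/x,1/x)$, and $\mathcal T(\Phi)=\Phi$.

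*Orbits.* Let $x=[x',u_1,t]$, $y=[y',u_2,s]$ and $u=u_2-u_1$. By (2.1.1), the $P$-orbit of $(x,y)$ amounts to $(t,s)$ and the $G_{n-1}$-orbit of $(x',y',u)$. Let $(a',b)$ be the invariants of the latter. Translating so that $u_1=0$, we get
$$A=\begin{pmatrix}A'&A'u\\ t^{-1}u^*y'&t^{-1}(s+u^*y'u)\end{pmatrix}.$$
Hence
$$e(Y-A)^{-1}x^{-1}e^*=\frac{a'(Y)}{t\,a(Y)},\qquad t\,\frac{a(Y)}{a'(Y)}=tY-s-Y\,u^*y'(Y-A')^{-1}u .$$
These formulas do not involve $D$, and they identify $\mathcal A_n$ with $\mathcal A_{n-1}\times(F^\times)^2$ up to null sets. By (2.1.1) and (2.1.2), $m_n$ becomes $m'_{n-1}\otimes|ts|^{-n-1/2}dt\,ds$.

*Transfer factors.* Row reduction gives $\delta(A,e)=t^{1-n}\det y'\cdot\overline{\delta(A',u)}$. Together with (3.1.2), this proves the following identity in the split case:
$$\Delta_n(x,y,e)\,\eta_D(\det x'\det y')=\vartheta\cdot\Delta_{n-1}(x',y',u),\qquad\vartheta=\eta\big(t^{n-1}\det A'\cdot\mathfrak d(a',b)\big).\tag{3.3.1}$$
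It also holds for $D=E$. Indeed $\eta(\mathfrak d(a',b))=\eta(\det x')$ in that case, and both sides equal $\lambda^{-n(n-1)/2}\eta(t^{n-1}\det y'\,(\det x')^n)$. The sign $\vartheta$ is a function on $\mathcal A_n$ that does not depend on $D$.

*Special functions.* Take $\Phi=\varphi_1\otimes\bar\varphi_2$ with
$$\varphi_i([x',u,t])=\eta_D(\det x')\,|\det x'|^{-1/2}\,\varphi'_i(x')\,\phi_i(u)\,\chi_i(t),\tag{3.3.2}$$
where $\varphi'_i,\phi_i,\chi_i$ are test functions. Put $\Phi'=\varphi_1'\otimes\bar\varphi_2'$ and $\phi(u)=\int\phi_1(v)\overline{\phi_2(v+u)}dv$. By (2.1.1) and (3.3.1),
$$\mu(\Phi)=\vartheta\cdot\mu'(\Phi'\otimes\phi)\otimes\chi_1(t)\overline{\chi_2(s)}\,|ts|^{-n}dt\,ds .$$
On the other hand, for $g\in G_{n-1}$,
$$\Omega_{\varphi_i}(g)(t',t)=|\det t'|^{-1/2}\,|g|^{1/2}\,\hat\phi_i(-eg)\,\Omega_{\varphi'_i}(g)(t')\,\chi_i(t).$$
Since $N\backslash P=N_{n-1}\backslash G_{n-1}$ and $\hat\phi(\xi)=\hat\phi_1(-\xi)\overline{\hat\phi_2(-\xi)}$, we obtain
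$$\mathcal T(\Phi)(t',t;s',s)=|\det t'\det s'|^{-1/2}\,\mathcal T(\Phi'\otimes\hat\phi)(t',s')\,\chi_1(t)\overline{\chi_2(s)} .$$
So define $\mathcal U_n$ in three steps: divide by $\vartheta|ts|^{-n}dt\,ds$; apply $\mathcal U_{n-1}\mathsf H$ in the variable $(a',b)$; multiply by $|\det t'\det s'|^{-1/2}$. This is an isomorphism onto a weighted $L^2$ space. By Lemma 3.2.1 and induction, $\mathcal U_n\mu(\Phi)=\mathcal T(\Phi)$.

*General functions.* Any $\varphi_i\in C_c^\infty(X)$ is the limit almost everywhere of a uniformly bounded sequence of finite sums of functions (3.3.2), supported in a fixed compact set. Along such sequences $\mathcal T$ converges by (2.2.2). Also $\mu$ converges in $\mathcal M_n$, by Lemma 3.1.1 and dominated convergence. This proves the identity for all pure tensors, and then for all $\Phi$ by continuity. ∎

We write superscripts $E$ and $\rm sp$ to distinguish the two algebras.

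**Corollary 3.3.2.** *(i) If $\mu(\Phi^E)=\mu(\Phi^{\rm sp})$, then $Z_{\sigma,\sigma'}(\Phi^E)=Z_{\sigma,\sigma'}(\Phi^{\rm sp})$ for all tempered $\sigma,\sigma'$.*

*(ii) If $Z_{\sigma,\sigma'}(\Phi^E\otimes\phi^E)=Z_{\sigma,\sigma'}(\Phi^{\rm sp}\otimes\phi^{\rm sp})$ for all tempered $\sigma,\sigma'$, then $\mu(\Phi^E\otimes\phi^E)=\mu(\Phi^{\rm sp}\otimes\phi^{\rm sp})$.*

*Proof.* In (i), the theorem and (2.2.4) give equality almost everywhere. Both sides are separately continuous by (C), and $\mu_{G'}$ has full support, so equality holds everywhere. Part (ii) holds because $\mathcal U_n$ and $\mathcal B\otimes\bar{\mathcal B}$ are injective. ∎

## 4 Character identities

### 4.1 Proof of Theorem 1

Consider the open set of $(x,y)$ such that $(x,y,e)$ has invariants in $\mathcal A_n$. It meets every regular $G$-orbit, and it maps submersively onto $\mathcal A_n$ with the $P$-orbits as fibers. Both $Z_{\sigma,\sigma'}$ and $\Delta_n(x,y,e)$ transform by $\omega$ under $P$. So on this set
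$$Z_{\sigma,\sigma'}(x,y)=\Delta_n(x,y,e)\,\Theta_{\sigma,\sigma'}(a,c)\tag{4.1.1}$$
for a generalized function $\Theta_{\sigma,\sigma'}$ on $\mathcal A_n$. For either $D$, every smooth compactly supported measure on $\mathcal A_n$ is of the form $\mu(\Phi)$ with $\Phi$ supported in this set. By Corollary 3.3.2(i), *$\Theta_{\sigma,\sigma'}$ does not depend on $D$.*

We compute it in the split case. Put $M'=\iota_\sigma\iota_{\sigma'}$. From (2.2.1),
$$Z_{\sigma,\sigma'}(f_1\otimes\bar f_2)=\sum_{W,W'}\langle M\sigma(f_1^\vee)W,\sigma'(f_2^\vee)W'\rangle\,\langle\iota_\sigma W,\iota_{\sigma'}W'\rangle=\operatorname{Trace}\big(M'\sigma'(\bar f_2)M\sigma(f_1^\vee)\big).$$
In terms of generalized functions,
$$Z^{\rm sp}_{\sigma,\sigma'}(x,xA)=\operatorname{Trace}\big(M\,\sigma(x)^{-1}M'\sigma'(x)\,\sigma'(A)\big).\tag{4.1.2}$$

If $\sigma'=\sigma$, this is $\operatorname{Trace}(\sigma(A)M)$, which transforms by $\eta$ under conjugation by $P'$. On the set described in Theorem 1, the $P'$-conjugacy classes are the fibers of the submersion $A\mapsto a$. So the trace equals $\eta(\delta(A,e))\theta_\sigma(a)$ for a generalized function $\theta_\sigma$, and $\Theta_{\sigma,\sigma}(a,c)=\theta_\sigma(a)$. Now (4.1.1) for $D=E$ is the identity of Theorem 1, and $\theta_\sigma$ is smooth by Lemma 2.3.1. ∎

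### 4.2 A descent formula

Let $Q\subset G'$ be the *lower* triangular parabolic subgroup with Levi factor $L=\mathrm{GL}_{n_1}(F)\times\mathrm{GL}_{n_2}(F)$ and radical $U^-$. Let $U$ be the opposite radical. For $f\in C_c^\infty(G')$ put
$$f^g(l)=\delta_Q(l)^{1/2}\int_{U^-}f(g^{-1}lug)\,du .$$
For a function $k(a_1,a_2)$, define a function on $\mathcal A_n$ by
$$k^\sharp(a,c)=\sum_{a=a_1a_2}\frac{\eta\big(\operatorname{Res}(a_1,a_2)\,\mathfrak d(a_1,c_1)\,(-1)^{n_1}a_1(0)\det w_{n_1}\big)}{d(a_1,a_2)}\,k(a_1,a_2),$$
where $c_1$ is the image of $c$ in $F_{a_1}$. For $D=E$, apply (3.1.2) to $\ker a_1(A)$. This gives
$$\Delta_n(x,y,\xi)\,k^\sharp(a,c)=\sum_{a=a_1a_2}\frac{\epsilon(a_1,a_2;x,y)}{d(a_1,a_2)}\,k(a_1,a_2).\tag{4.2.1}$$

In the split case the invariants of $(x,xA,(\xi,\xi'))$ are given by $\mathrm{Tr}(cY^i)=\xi A^iv$, where $v=x^{-1}\,{}^t\xi'$. We then write $k^\sharp(A,\xi,v)$.

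**Lemma 4.2.1.** *Suppose that $k$ is continuous and that the left side below converges absolutely, term by term in the sum defining $k^\sharp$. Then*
$$\int_{G'}f(A)\,\eta(\delta(A,\xi))\,k^\sharp(A,\xi,v)\,dA=\int_{Q\backslash G'}\eta(g)\int_Lf^g(l)\,\eta(w_{n_1}l_1)\,\eta\big(\delta(l_1,(gv)_1)\,\delta(l_2,(\xi g^{-1})_2)\big)\,k(l)\,dl\,dg,$$
*where $k(l)$ is the value of $k$ at the characteristic polynomials of $l_1,l_2$.*

*Proof.* The cosets $Qg$ with $gAg^{-1}\in Q$ correspond to the factorizations $a=a_1a_2$. The change of variables $A=g^{-1}lug$ produces the factor $d(a_1,a_2)^{-1}$, as in the formula for induced characters [vD]. To compare the signs, we may assume $gAg^{-1}=l$. Write $\xi g^{-1}=(\xi_1,\xi_2)$ and $gv=(v_1,v_2)$. Diagonalizing $l$ over $\bar F$ gives
$$\delta(A,\xi)=\det g\cdot\operatorname{Res}(a_1,a_2)\,\delta(l_1,\xi_1)\,\delta(l_2,\xi_2),\qquad\mathfrak d(a_1,c_1)=\delta(l_1,\xi_1)\,\delta(l_1,v_1).$$
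The lemma follows. ∎

### 4.3 Proof of Theorem 2

For a tempered $\sigma$, a nonzero row $\xi=eh^{-1}$ and a nonzero column $v=h\,{}^te$, the operators
$$M_\sigma(\xi)=\eta(h)\,\sigma(h)M\sigma(h)^{-1},\qquad M^\vee_\sigma(v)=\eta(h)\,\sigma(h)\,\iota_\sigma M\iota_\sigma\,\sigma(h)^{-1}$$
do not depend on the choice of $h$. We have $\operatorname{Trace}(\sigma(A)\iota_\sigma M\iota_\sigma)=\operatorname{Trace}(\sigma({}^tA)M)$. So Theorem 1 gives, for $a$ separable and $\xi,v$ cyclic,
$$\operatorname{Trace}(\sigma(A)M_\sigma(\xi))=\eta(\delta(A,\xi))\theta_\sigma(a),\qquad\operatorname{Trace}(\sigma(A)M^\vee_\sigma(v))=\eta(\delta(A,v))\theta_\sigma(a).\tag{4.3.1}$$

Let $\sigma=\sigma_1\times\sigma_2$ and $\sigma'=\sigma_1\eta\times\sigma_2$. Realize both as induced from $Q$, on functions $\mathbf f$ with values in the Whittaker model of $\sigma_1\otimes\sigma_2$. We pass to Whittaker models of $G'$ by the Jacquet integral $W_{\mathbf f}(g)=\int_U\mathbf f(ug)(1)\psi_n(u)^{-1}du$.

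**Lemma 4.3.1.** *The operators $M:\sigma\to\sigma'$ and $M':\sigma'\to\sigma$ are given, for almost all $g$, by*
$$(M\mathbf f)(g)=\eta(g)\big(1\otimes M_{\sigma_2}((eg^{-1})_2)\big)\mathbf f(g),\qquad (M'\mathbf f)(g)=\eta(w_{n_1})\big(M^\vee_{\sigma_1}((g\,{}^te)_1)\otimes1\big)\mathbf f(g).$$

*Proof.* The right sides transform correctly under left translation by $Q$, so they define unitary operators between the induced spaces. The first is $(P',\eta)$-equivariant, like $M$. The second is ${}^tP'$-equivariant, like $M'$. By Schur's lemma each formula holds up to a scalar.

By definition, $W_{M\mathbf f}(1)=W_{\mathbf f}(1)$ and $W_{M'\mathbf f}(w)=W_{\mathbf f}(w)$ whenever the vectors involved are smooth. For $g\in U$, the first proposed multiplier is $1\otimes M$. For $g\in Uw$, the second is $\sigma_1(w_{n_1})\iota_{\sigma_1}M\iota_{\sigma_1}\sigma_1(w_{n_1})\otimes1$. Each preserves evaluation at $1$.

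Kirillov models contain the smooth functions of compact support modulo $N'$ (for $F=\mathbb R$, see [J3]). Hence each multiplier sends some smooth vector with nonzero value at $1$ to a smooth vector. Take $\mathbf f$ supported in $QU$, respectively $QUw$, and given there by this vector times a test function on $U$. Then the Jacquet integrals converge, and they show that the scalars are $1$. ∎

Fix $x$ and put $v=x^{-1}\,{}^te$. By the lemma, $M\sigma(x)^{-1}M'\sigma'(x)$ is multiplication by the bounded function
$$\beta(g)=\eta(g)\,\eta(w_{n_1})\,M^\vee_{\sigma_1}((gv)_1)\otimes M_{\sigma_2}((eg^{-1})_2).$$
Let $f$ be a test function supported on those $A$ for which $a$ is separable and $e,v$ are cyclic. By Dixmier–Malliavin, $\sigma'(f)$ is a finite sum of products of two Hilbert–Schmidt operators with continuous kernels on $Q\backslash G'$. So the trace of $\beta\sigma'(f)$ is the integral over the diagonal,
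$$\int_{Q\backslash G'}\operatorname{Trace}\big(\beta(g)\,(\sigma_1\eta\otimes\sigma_2)(f^g)\big)\,dg .$$
On the support of $f^g$, the vectors $(gv)_1$ and $(eg^{-1})_2$ are cyclic for $l_1$ and $l_2$, because they are images of cyclic vectors in quotient modules. By (4.3.1), the last integral is the right side of Lemma 4.2.1 for $k=\theta_{\sigma_1}\otimes\theta_{\sigma_2}$ and $\xi=e$.

By (4.1.2), this proves $\Theta_{\sigma,\sigma'}=(\theta_{\sigma_1}\otimes\theta_{\sigma_2})^\sharp$. Theorem 2 follows from (4.1.1) and (4.2.1). ∎

### 4.4 Endoscopic transfer and the fundamental lemma

From now on $G$ and $X$ refer to $D=E$. For $x^{-1}y$ semisimple, let $O(x,y;\Phi)$ be the integral of $\Phi$ over the orbit of $(x,y)$, multiplied by the Kottwitz sign of $G_{x,y}$. Stabilizers that are inner forms of one another get compatible measures. Put
$$SO(a,\Phi)=\sum\epsilon_n(x)\,O(x,y;\Phi),$$
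the sum being over the semisimple orbits with polynomial $a$. A test function $\Phi^{n_1,n_2}$ on $X_{n_1}^2\times X_{n_2}^2$ is a *transfer* of $\Phi$ if, whenever $a=a_1a_2$ is separable,
$$SO(a_1,a_2;\Phi^{n_1,n_2})=d(a_1,a_2)\sum\epsilon(a_1,a_2;x,y)\,O(x,y;\Phi).\tag{4.4.1}$$
By Weyl's integration formula, this means that for all test functions $k$ on the separable locus,
$$\int\epsilon_{n_1}\epsilon_{n_2}\,k\,\Phi^{n_1,n_2}=\int\Phi(x,y)\sum_{a=a_1a_2}\frac{\epsilon(a_1,a_2;x,y)}{d(a_1,a_2)}k(a_1,a_2)\,dx\,dy.\tag{4.4.2}$$
We use the same definitions at split places of a number field, where $E=F\times F$ and $\eta=1$.

**Proposition 4.4.1.** *In each of the following cases, transfers exist and (4.4.1) holds for all coprime $a_1,a_2$.*

1. *$E$ is split.*
2. *$F$ is $p$-adic and $E$ is a field. The transfer can be chosen with $x_1,x_2$ in any prescribed orbits that have quasi-split stabilizers.*
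3. *$E/F=\mathbb C/\mathbb R$, and $\Phi$ and $\Phi^{n_1,n_2}$ are supported on positive definite matrices. Here $SO(a_1,a_2;\Phi^{n_1,n_2})=0$ if $a_1,a_2$ are not coprime.*

*Proof.* These are known facts. Case 1 is parabolic descent.

In case 2, fix the orbit of $x$. The $O(x,y;\Phi)$ are then the orbital integrals of a test function on the $x$-self-adjoint matrices, that is, on a unitary Lie algebra. Up to a smooth function of $a_1(0)$ and $a_2(0)$, the product $d\epsilon$ is the Langlands–Shelstad factor [Xi, §3.3]. So transfers exist by [Xi]. The extension to coprime $a_1,a_2$ is the extension of endoscopic matching to equisingular semisimple classes ([K2, §3], [LS, §2.4]), carried to the Lie algebra by scaling and the exponential map.

In case 3 there is one orbit for each $a$ with positive roots. Up to normalization, the orbital integral is a smooth compactly supported symmetric function of the roots. The factor $d\epsilon$ is $\operatorname{Res}(a_1,a_2)$ times a smooth function. The product is smooth and symmetric in each set of roots, so by Glaeser's theorem it is an orbital integral on $X_{n_1}^2\times X_{n_2}^2$. The remaining assertions follow by continuity. ∎

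Now let $E/F$ and $\psi$ be unramified, with odd residue characteristic. Let $K,K'$ be the standard maximal compact subgroups of $G,G'$, and $\mathcal H$ the spherical Hecke algebra of $G'$. For $h\in\mathcal H$, put $h^*(g)=\overline{h(g^{-1})}$, let $h^L$ be the constant term, and let $\hat h(\sigma)$ be the eigenvalue of $\sigma(h^\vee)$ when $K'$ has volume one.

Each $h\in\mathcal H$ matches a unique $K$-invariant function $\varphi_h\in C_c^\infty(X)$, and the unit matches $\mathbf 1_{X(\mathcal O)}$. This is Jacquet's fundamental lemma [J2], as extended by Offen [O2] through Hironaka's spherical transform [Hi]. At split places put $\varphi_h=h$. Set
$$\Phi_{h_1,h_2}=\operatorname{vol}(K)^{-1}\,\varphi_{h_1}\otimes\overline{\varphi_{h_2^*}},$$
and use the same notation for $L$.

**Proposition 4.4.2.** *The stable orbital integrals of $\Phi_{h_1,h_2}$ depend only on $h_1*h_2$. The function $\eta(\det y_1)\,\Phi_{h_1^L,h_2^L}$ is a transfer of $\Phi_{h_1,h_2}$.*

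*Proof.* Let $E$ be a field. The Whittaker function $W^\sigma_{\varphi_h}$ is spherical, with value $W^\sigma_h(1)$ at $1$. By the unramified Rankin–Selberg computation [JS, I, Proposition 2.3],
$$Z_{\sigma,\sigma'}(\Phi_{h_1,h_2}\otimes\mathbf 1_{\mathcal O_E^n})=W^\sigma_{h_1}(1)\,\overline{W^{\sigma'}_{h_2^*}(1)}\;L(1,\sigma\times\sigma'^\vee)\,L(1,\sigma\times\sigma'^\vee\eta).$$
For split $D$, the function $\operatorname{vol}(K')^{-2}\,h_1\otimes\overline{h_2^*}\otimes\mathbf 1_{\mathcal O^n\times\mathcal O^n}$ gives the same value. By Corollary 3.3.2(ii), the two measures $\mu$ agree.

Integrate $k^\sharp$ against them, and now give $K'$ volume one. By (4.2.1), the right side of (4.4.2) for $\Phi_{h_1,h_2}$ equals
$$\int_{G'\times G'}\int_{\mathcal O^n\times\mathcal O^n}h_1(x)\,\overline{h_2^*(xA)}\;\eta(\delta(A,\xi))\,k^\sharp(A,\xi,x^{-1}v)\,d\xi\,dv\,dx\,dA.\tag{4.4.3}$$
At a split place this formula is immediate. If $n_1=0$ then $k^\sharp=k(a)$, and integrating over $x$ proves the first assertion.

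For general $n_1$, apply Lemma 4.2.1 with $g\in K'$. The element $g$ is absorbed by changing the variables $x$ and $\xi$. Write $x=k'q$ with $k'\in K'$ and $q\in Q$, and let $(x_1,x_2)$ be the Levi component of $q$. The element $k'$ is absorbed by $v$, and $(q^{-1}v)_1=x_1^{-1}v_1$. The two integrations over $U^-$ produce constant terms, so (4.4.3) becomes
$$\int_{L\times L}\int_{\mathcal O^{n_1}\times\mathcal O^{n_2}}h_1^L(x)\,\overline{(h_2^L)^*(xl)}\;\eta(l_1)\,\eta\big(\delta(l_1,x_1^{-1}v_1)\,\delta(l_2,\xi_2)\big)\,k(l)\,dv_1\,d\xi_2\,dx\,dl .$$
This is the product of the expressions given by the same computation for the partitions $(n_1,0)$ and $(0,n_2)$. By definition, the transfer for $(n_1,0)$ is multiplication by $\eta(\det y_1)$, and the transfer for $(0,n_2)$ is the identity. This proves the second assertion. ∎

## 5 The stable trace formula

We keep the assumptions of Theorem 3. All adelic groups carry Tamagawa measures.

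### 5.1 Geometric expansion

Define $SO(a,\Phi)$ as in §4.4, summing over the semisimple $G(\mathbb A)$-orbits with polynomial $a$. The factor $\prod_v\epsilon_{n,v}$ equals $1$ on $X^+$.

Let $S$ be a finite set of places outside which Proposition 4.4.2 applies, and which contains a finite inert place. We give $G(\mathbb A^S)$ the measure complementary to the local measures in $S$. Let $\mathcal H$ now denote the spherical Hecke algebra of $G'(\mathbb A^S)$, and $\mathcal H^+$ the subalgebra of functions supported on $\eta\circ\det=1$.

Enlarging $S$, we may write the given function as $\Phi=\Phi_S\otimes\Phi_{1,1}$. For $\beta=h_1\otimes h_2$ put $\Phi(\beta)=\Phi_S\otimes\Phi_{h_1,h_2}$, and extend linearly. If $\beta\in\mathcal H^+\otimes\mathcal H^+$, this is supported in $X^+\times X^+$. By §4.4 it has the transfer
$$\Phi^{n_1,n_2}(\beta)=\Phi_S^{n_1,n_2}\otimes\Phi_{1,h},\qquad \hat h(\sigma_1\otimes\sigma_2)=\hat h_1(\sigma_1\boxplus\sigma_2)\,\hat h_2(\sigma_1\eta\boxplus\sigma_2).\tag{5.1.1}$$

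We choose $\Phi_S^{n_1,n_2}$ so that $x_i\in X_{n_i}^+$ on the support of this transfer. If $n_i$ is odd, both orbits at a finite inert place have quasi-split stabilizers, so we can prescribe $\eta(\det x_i)$. If $n_i$ is even, we take $x_i$ split outside $S_0$, and then $\eta(\det x_i)=(-1)^{|S_0|n_i/2}=1$. This is the only use of the parity of $|S_0|$.

**Proposition 5.1.1.** *For $\beta\in\mathcal H^+\otimes\mathcal H^+$,*
$$\mathrm{RTF}(\Phi(\beta))=2\,\mathrm{STF}_n(\Phi(\beta))+\sum_{0<n_1<n}(\mathrm{STF}_{n_1}\otimes\mathrm{STF}_{n_2})(\Phi^{n_1,n_2}(\beta)).$$

*Proof.* Finitely many rational orbits contribute. For each of them, $x^{-1}y$ is semisimple with real eigenvalues at $S_0$. Let $p_1,\dots,p_r$ be the distinct irreducible factors of $a$. Then each $E\otimes F_{p_i}$ is a field. The orbit amounts to a Hermitian space for $(E\otimes F_{p_i})/F_{p_i}$ on each $\ker p_i(x^{-1}y)$. The stabilizer is the product of their unitary groups; it is anisotropic and has Tamagawa number $2^r$. Its Kottwitz signs have product $1$.

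By Landherr's theorem, an adelic orbit with polynomial $a$ contains at most one rational orbit. It contains one exactly when the $r$ signs $\eta(\operatorname{disc}y|_{\ker p_i})$ equal $1$. Fourier inversion on $\{\pm1\}^r$ gives
$$\mathrm{RTF}(\Phi(\beta))=\sum_{a_1,a_2\text{ coprime}}\ \sum_{(x,y)}\eta(\operatorname{disc}y|_{\ker a_1})\,O(x,y;\Phi(\beta)),$$
where $(x,y)$ runs over the semisimple adelic orbits with polynomial $a_1a_2$.

The product formula and Proposition 4.4.1 identify the inner sum with $SO(a_1,a_2;\Phi^{n_1,n_2}(\beta))$. Pairs that are not coprime may be added, since their terms vanish at $S_0$. Finally, the two extreme terms agree because $\eta(\det y)=1$ on $X^+$. ∎

### 5.2 Spectral expansion

By Langlands and Mœglin–Waldspurger [MW], $\Pi(G)$ consists of the unordered families $\pi=(\mathrm{Sp}(\rho_i,m_i))_i$ of total rank $n$, with $\rho_i$ unitary cuspidal. In the coordinates $\rho_i|\cdot|^{\sqrt{-1}\,t_i}$, the measure $d\pi$ is $\prod dt_i/2\pi$. The same holds for $G'$. We call $\pi$ *general* if it avoids a countable union of hyperplanes in its component, which we enlarge as needed.

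Consider the families $\sigma=(\mathrm{Sp}(\tau_i,m_i))_i$ with $\tau_i\not\simeq\tau_i\eta$ for all $i$. On these, $\mathrm{BC}$ preserves measures locally, and its fibers are obtained by twisting the $\tau_i$ by $\eta$ independently [AC]. The other families map to a null set. Put
$$\sigma^\natural=\mathop{\boxplus}_i\ \mathop{\boxplus}_{j=1}^{m_i}\ \tau_i\eta^{j-1}|\cdot|^{\frac{m_i+1}2-j},\qquad\sigma^\dagger=(\mathrm{Sp}(\tau_i\eta^{m_i-1},m_i))_i .$$
Then $\sigma^{\dagger\natural}$ is the Hermitian dual of $\sigma^\natural$.

Let $\varphi\in C_c^\infty(X(\mathbb A))$ be supported on matrices that are positive definite at $S_0$. The function $\Sigma\varphi(g)=\sum_{x\in X(F)}\varphi(x\cdot g)$ has compact support modulo $G(F)$. Define a vector $\Lambda_\varphi(\pi)$ of the induced representation $I(\pi)$ by $\langle\mathbf f,\Lambda_\varphi(\pi)\rangle=\langle\mathrm{Eis}(\mathbf f),\Sigma\varphi\rangle$. Then
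$$\mathrm{RTF}(\varphi_1\otimes\bar\varphi_2)=\int_{\Pi(G)}\langle\Lambda_{\varphi_1}(\pi),\Lambda_{\varphi_2}(\pi)\rangle\,d\pi,\tag{5.2.1}$$
and the integral converges absolutely.

We recall the formula of [FLO, §§11–12] for anisotropic unitary periods of cuspidal Eisenstein series. Let $\rho_1\otimes\dots\otimes\rho_k$ be a unitary cuspidal representation of a standard Levi subgroup, and let $z\in\mathbb C^k$. Then
$$\langle\mathrm{Eis}(\mathbf f,z),\Sigma\varphi\rangle=\sum_\tau\mathcal P^\tau(\mathbf f,\varphi,z),$$
where $\tau=(\tau_j)$ runs over the tuples with $\mathrm{BC}(\tau_j)=\rho_j$. The meromorphic functions $\mathcal P^\tau$ have two descriptions, for factorizable data and $S$ large.

**(a)** For a constant $C_\tau^S$,
$$\mathcal P^\tau=C^S_\tau\prod_{i<j}\frac{L^S(z_i-z_j,\tau_i\times\tau_j^\vee\eta)}{L^S(1+z_i-z_j,\tau_i\times\tau_j^\vee)}\prod_{v\in S}\mathcal P_v(z).$$
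Here $\mathcal P_v$ is the integral against $\bar\varphi_v(x)$ of a local open period. This is the meromorphic continuation of the $G_x$-invariant functional obtained by integrating over the open $G_x$-orbits of the flag variety.

**(b)** For general imaginary $z$, put $\sigma=\boxplus\,\tau_j|\cdot|^{z_j}$. Then $\mathcal P^\tau=\langle\mathbf f,\Lambda^\sigma_\varphi\rangle$, where the Whittaker function of $\mathrm{Eis}(\Lambda_\varphi^\sigma)$ is spherical outside $S$ and equals $L^{S,*}(1,\sigma\times\sigma^\vee)^{-1}\prod_{v\in S}W^{\sigma_v}_{\varphi_v}$ on $G(F_S)$.

Description (a) comes from unfolding, and (b) is the spectral form of the Jacquet–Ye comparison. By (b) and analytic continuation, replacing $\mathbf 1_{X(\mathcal O^S)}$ by $\varphi_h$ multiplies $\mathcal P^\tau$ by $\widehat{h^*}(\boxplus\,\tau_j|\cdot|^{z_j})$. Replacing $\tau$ by $\tau\eta$ has the same effect as multiplying $\varphi$ by $\eta\circ\det$.

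**Proposition 5.2.1.** *For general $\pi\in\Pi(G)$ there is a decomposition $\Lambda_\varphi(\pi)=\sum_{\mathrm{BC}(\sigma)=\pi}\Lambda^\sigma_\varphi$, where $\langle\cdot,\Lambda_\varphi^\sigma\rangle$ is the iterated residue of the Euler product $\mathcal P^\tau$ at the point $\sigma^\natural$. Moreover*
$$\Lambda^\sigma_{\varphi_S\otimes\varphi_h}=\hat h(\sigma^{\dagger\natural})\,\Lambda^\sigma_{\varphi_S\otimes\mathbf 1},\qquad \Lambda^{\sigma\eta}_\varphi=\Lambda^\sigma_{(\eta\circ\det)\varphi}.\tag{5.2.2}$$

*Proof.* Take the cuspidal datum in which each $\rho_i$ is repeated $m_i$ times, forming a *block*, and renumber it as $\rho_1,\dots,\rho_k$. Let $z^0$ be $(\frac{m_i-1}2,\dots,\frac{1-m_i}2)$ on the $i$-th block. Let $q(z)=\prod(z_j-z_{j+1}-1)$, over consecutive indices in a common block. By [MW], $\lim_{z\to z^0}q(z)\mathrm{Eis}(\mathbf f,z)$ is the Eisenstein series of the image of $\mathbf f$ under a surjection onto $I(\pi)$.

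We claim that each $\mathcal P_v$ is holomorphic at $z^0$. At $v\in S_0$ it is an integral over a compact set. At the other places we use the fact that the $\rho_{j,v}$ are unitary generic, so their exponents lie in $(-\frac12,\frac12)$. At a split place, $\mathcal P_v$ is given by a standard intertwining operator. Its rank one factors converge inside a block, where $z^0_i-z_j^0\ge1$, and they are holomorphic between blocks because $\pi$ is general.

At a finite inert place we adapt an argument of [BP, §5.3]. Suppose there is a pole. The leading Laurent coefficient along a generic line is a nonzero $G_x$-invariant functional that vanishes on sections supported in the open orbits. By [FLO, Lemma 6.4], there are then a symmetric non-diagonal matrix $(n_{ij})$ and subquotients $\rho_{ik}\otimes\dots\otimes\rho_{i1}$ of Jacquet modules of $\rho_{i,v}|\cdot|^{z_i^0}$, with $\rho_{ij}$ of rank $n_{ij}$ and Galois conjugate to $\rho_{ji}$.

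Take $i$ minimal such that $n_{ij}\neq0$ for some $j\ne i$, and then take $j$ maximal. So $j>i$, the factor $\rho_{ij}$ comes first in its Jacquet module, and $\rho_{ji}$ comes last in its own. Comparing central characters shows that $i$ and $j$ lie in the same block, since $\pi$ is general. Let $\alpha$ be the real number such that $\rho_{ij}|\cdot|^{-\alpha}$ has unitary central character. Casselman's criterion gives
$$z_i^0-\tfrac12<\alpha<z_j^0+\tfrac12 .$$
This contradicts $z^0_i-z^0_j\ge1$, and the claim follows.

By (a), the only possible poles of $\mathcal P^\tau$ through $z^0$ are therefore simple poles along $z_j-z_{j+1}=1$, for those $j$ with $\tau_{j+1}=\tau_j\eta$. So $q\mathcal P^\tau$ is holomorphic at $z^0$. It vanishes there unless $\tau$ alternates in every block, that is, unless $\boxplus\,\tau_j|\cdot|^{z^0_j}=\sigma^\natural$ for some $\sigma$ above $\pi$.

These $\sigma^\natural$ define distinct characters of $\mathcal H$ [JS, II]. Varying $h$, we can thus write each surviving term as a linear combination of functionals $\langle\cdot,\Lambda_{\varphi_S\otimes\varphi_h}(\pi)\rangle$. So it factors through $I(\pi)$ and defines $\Lambda^\sigma_\varphi$. The relations (5.2.2) follow from the corresponding properties of $\mathcal P^\tau$. ∎

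We can now define the spectral terms of Theorem 3:
$$\mathcal Z_\sigma(\varphi_1\otimes\bar\varphi_2)=\langle\Lambda^{\sigma^\dagger}_{\varphi_1},\Lambda^\sigma_{\varphi_2}\rangle .$$
We put $\mathcal Z_\sigma=0$ if some $\tau_i\simeq\tau_i\eta$. If all $m_i=1$, then (b) and the Rankin–Selberg formula for the inner product on $I(\pi)$ ([JS], [FLO, Appendix A]) give (1.2.1).

### 5.3 End of the proof of Theorem 3

It remains to prove that
$$\mathrm{STF}_n(\Phi)=\int_{\Pi(G)}\ \sum_{\mathrm{BC}(\sigma)=\pi}\mathcal Z_\sigma(\Phi)\,d\pi,\tag{5.3.1}$$
with absolute convergence. We begin with two remarks.

First, it suffices to treat pure tensors. Indeed, the $L^1$-norm of the integrand is then a finite lower semicontinuous seminorm in each of $\varphi_1,\varphi_2$. By Banach–Steinhaus it is jointly continuous once supports and levels are fixed. So (5.3.1) extends to completed tensor products, including test functions on $X_{n_1}^2\times X_{n_2}^2$.

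Second, (5.3.1) holds trivially for functions supported where $x\in X^+$, $y$ is positive definite at $S_0$ and $\eta(\det y)=-1$. No rational $a$ contributes to the left side, and $\mathcal Z_{\sigma\eta}=-\mathcal Z_\sigma$ on the right.

We now argue by induction on $n$. For $\sigma,\sigma'$ above a general $\pi$, define a character of $\mathcal H^+\otimes\mathcal H^+$ by
$$\chi_{\sigma,\sigma'}(h_1\otimes h_2)=\hat h_1(\sigma^\natural)\,\hat h_2(\sigma'^\natural).$$
It determines each of $\sigma,\sigma'$ exactly up to twisting by $\eta$. Call it *diagonal* if $\sigma'\in\{\sigma,\sigma\eta\}$. Let $\mathcal I$ be the kernel of the multiplication map $\mathcal H^+\otimes\mathcal H^+\to\mathcal H^+$. The diagonal characters are exactly those that vanish on $\mathcal I$.

By (5.2.1) and (5.2.2),
$$\mathrm{RTF}(\Phi(\beta))=\int\sum_{\sigma,\sigma'}\langle\Lambda^{\sigma^\dagger}_{\varphi_1},\Lambda^{\sigma'}_{\varphi_2}\rangle\,\chi_{\sigma,\sigma'}(\beta)\,d\pi .$$
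Since $\Lambda^{\sigma\eta}_{\varphi_2}=\Lambda^\sigma_{\varphi_2}$, the diagonal part of the integrand is $2\sum_\sigma\mathcal Z_\sigma(\Phi)\chi_{\sigma,\sigma}(\beta)$.

Let $0<n_1<n$. By the two remarks, the induction hypothesis applies to the transfer (5.1.1). It expresses the corresponding term of Proposition 5.1.1 as an absolutely convergent integral over $\Pi(G)$. The integrand is a linear combination, with coefficients independent of $\beta$, of the characters $\chi_{\sigma_1\boxplus\sigma_2,\ \sigma_1\eta\boxplus\sigma_2}(\beta)$. None of these is diagonal.

Proposition 5.1.1 therefore gives an absolutely convergent expansion
$$2\,\mathrm{STF}_n(\Phi(\beta))=\int\Big(2\sum_\sigma\mathcal Z_\sigma(\Phi)\chi_{\sigma,\sigma}(\beta)+r_\pi(\beta)\Big)d\pi,\tag{5.3.2}$$
where $r_\pi$ is a finite linear combination of non-diagonal characters. We show that $r_\pi=0$ almost everywhere.

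Let $\beta\in\mathcal I$. The left side of (5.3.2) vanishes by Proposition 4.4.2, and so does the diagonal part. Base change maps the spherical Hecke algebra of $G(\mathbb A^S)$ into $\mathcal H^+$, and $\mathcal I$ is an ideal. Hence
$$\int r_\pi(\beta)\,\hat f(\pi)\,d\pi=0$$
for every $f$ in that Hecke algebra. By Stone–Weierstrass and strong multiplicity one [JS, II], $r_\pi(\beta)=0$ for almost all $\pi$.

Since $\mathcal I$ has countable dimension, $r_\pi$ vanishes on $\mathcal I$ for almost all $\pi$. Distinct characters that do not vanish on an ideal remain linearly independent on it. So $r_\pi=0$ almost everywhere, and (5.3.2) for $\beta=1$ is (5.3.1). ∎

**Final remark.** The stable term attached to $\sigma$ pairs $\Lambda^\sigma$ with $\Lambda^{\sigma^\dagger}$, and $\sigma^\dagger$ is obtained by twisting the Speh factors of even length. This is the analogue for $X$ of the shift by the element $s_\psi$ in Arthur's character relations. Definiteness is what makes the trace formula converge in Theorem 3. For isotropic forms one would need truncation and weighted orbital integrals, which we have not treated. Nor have we treated the case where $|S_0|$ is odd, in which the transfers may lie on orbits without rational points.
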